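\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\cP{\mathcal P}
\newcommand\cX{\mathcal X}
\newcommand\fa{\mathfrak a}
\newcommand\eps{\epsilon}

\begin{document}
\title{The ergodic theorem for word metrics on $SL_3(\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every finite symmetric generating set of $SL_3(\ZZ)$, the uniform averages on word spheres and balls converge to the integral, almost everywhere and exponentially fast, in every totally ergodic action. The reason is that their norms decay exponentially, uniformly over all weakly mixing unitary representations. In particular, subgroups of infinite index have a uniform growth gap in every word metric. The proof combines entropy, the geometry of flats, and dimension bounds for Furstenberg sets.
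\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set $S$ and word length $|\cdot|$. Write $S_n,B_n$ for the sphere and the ball of radius $n$, and $\sigma_n,\bar\sigma_n$ for the uniform probability measures on them. When $\Gamma$ acts on a probability space $(X,m)$ preserving the measure, a probability measure $\mu$ on $\Gamma$ defines the average
$$\mu(f)(x)=\sum_g\mu(g)f(g^{-1}x).$$
The ball averaging problem \cite{N2} asks whether $\bar\sigma_n(f)$ converges almost everywhere to $\int f\,dm$.

For groups of exponential growth, progress has depended largely on negative curvature. Free groups with free generators were treated spectrally in \cite{N1,NS}, by Markov operators in \cite{Bu}, and by covering arguments along horospheres in \cite{BN1}, the starting point of this paper. For hyperbolic groups see \cite{FN,BKK,BN2}. Each of these methods uses a description of the word geodesics.

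For lattices in simple Lie groups of higher rank, Gorodnik and Nevo \cite{GN} proved ergodic theorems for balls defined by the ambient Lie group. A word ball, however, may occupy an exponentially small part of the smallest such ball containing it, and no description of the geodesics is available for a general generating set. Property (T) controls convolution powers, but it does not by itself prevent word balls from concentrating on a subgroup of infinite index. Our aim is to overcome these difficulties for $SL_3(\ZZ)$, with no assumption on the generators.

\subsection{Statement of the main theorems}

From now on $\Gamma=SL_3(\ZZ)$, the set $S$ is arbitrary, and $h=\lim\frac1n\log|S_n|>0$. An action is \emph{totally ergodic} if every subgroup of finite index is ergodic.

\begin{thm}\label{thm:erg}
Let $\mu_n=\sigma_n$ or $\mu_n=\bar\sigma_n$. In every totally ergodic measure-preserving action of $\Gamma$ on a probability space $(X,m)$, the averages $\mu_n(f)$ converge almost everywhere to $\int f\,dm$ for every $f\in L\log L$. For $1<p<\infty$ there are $c_p,C_p>0$, depending only on $p$ and $S$, such that
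$$\Big\|\sup_n e^{c_pn}\Big|\mu_n(f)-\int f\,dm\Big|\Big\|_p\le C_p\|f\|_p.$$
\end{thm}

\begin{remark}\label{rem}
The convergence holds for any probability measures $\mu_n\le e^{o(n)}\bar\sigma_n$. This is the counterpart of the sector averages of \cite{BN1}. In an arbitrary measure-preserving action, the same statements hold for $\mu_n(f-\EE[f|\mathcal F])$, with limit $0$, where $\mathcal F$ is generated by the sets with finite orbit.
\end{remark}

Theorem \ref{thm:erg} comes from a spectral estimate. A unitary representation is \emph{weakly mixing} if it has no nonzero finite-dimensional subrepresentation.

\begin{thm}\label{thm:main}
There are $c,C>0$, depending only on $S$, such that $\|\pi(\sigma_n)\|\le Ce^{-cn}$ for every weakly mixing unitary representation $\pi$ of $\Gamma$ and every $n$.
\end{thm}

\begin{cor}\label{cor:gap}
There are $c,C>0$, depending only on $S$, such that $|g\Lambda\cap B_n|\le Ce^{-cn}|B_n|$ for every $g\in\Gamma$ and every subgroup $\Lambda$ of infinite index.
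\end{cor}

Growth gaps of this kind were proved for the Riemannian metric in higher rank in \cite{Le}, and for hyperbolic Kazhdan groups in \cite{CDS}. Independence of the generators is not a formal consequence of property (T): Skenderi and Yehuda \cite{SY} showed that $\Gamma\times\Gamma$ has a growth gap for one generating set and none for another.

Two questions are left open. We do not determine the behaviour of word balls in finite quotients of $\Gamma$, and we do not treat other lattices, such as $SL_d(\ZZ)$ with $d\ge4$.

\subsection{On the ideas behind the proof}

If Theorem \ref{thm:main} fails, there is a stationary random word geodesic of entropy $h$ along which matrix coefficients stay large. Take two independent segments $A,B$ with random lengths of order $L$, and form $AsB$, where $s$ is a short random element. Averaging over $s$ makes matrix coefficients small, so it should be possible to read off from $AsB$ where $s$ was inserted. There would then be about $L$ times too many such elements in a ball.

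Insertion arguments are familiar in negative curvature \cite{AL,DY}. In higher rank they meet a new obstacle: the product $AsB$ follows a flat, and it might have many other factorizations along parallel lines of that flat. The main step is to exclude these. We encode two parallel geodesics alternately, each with the help of the other, and find that they can exist only if certain partial entropies are extremal. The theorem of Orponen and Shmerkin on Furstenberg sets then forces the geodesic to have full dimension in the flag variety. That case is ruled out by the decay of matrix coefficients of $SL_3(\RR)$.

This dichotomy is inspired by the high entropy method of Einsiedler and Katok \cite{EK}. The partial entropies are of Ledrappier--Young type, as in \cite{LL}. As in \cite{EKL}, an exceptional case has to be handled arithmetically.

\subsection{Outline of the paper}

Sections \ref{sec:count} and \ref{sec:proc} contain the counting estimates and the construction of the random geodesic. The exceptional case is analyzed in \S\ref{sec:deg}, and parallel geodesics in \S\ref{sec:par}. The insertion argument occupies \S\ref{sec:ins}. In \S\ref{sec:sing} we treat geodesics of singular direction, and \S\ref{sec:end} completes the proofs.

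\section{Flats and counting}\label{sec:count}

Let $G=SL_3(\RR)$ and $\fa=\{x\in\RR^3:\sum x_i=0\}$. For $x\in\fa$, let $e^x$ be the corresponding diagonal matrix, and put $\alpha(x)=x_1-x_2$, $\beta(x)=x_2-x_3$ and $\ell=\alpha+\beta$. Let $\kappa(g)\in\fa$ list the logarithms of the singular values of $g$ in decreasing order. Then $\rho(g,g')=\|\kappa(g^{-1}g')\|$ is the distance in the nonpositively curved space $G/SO(3)$. A \emph{frame} $k\in G$ defines the flat $ke^{\fa}$, in which $ke^x$ has \emph{position} $x$ and \emph{level} $\ell(x)$. To compare frames we write $j^x=e^{-x}je^x$ and use
\begin{equation}\label{entries}
(j^y)_{rs}=(j^x)_{rs}\exp\big((y-x)_s-(y-x)_r\big).
\end{equation}

The letters $c,C$ denote positive constants whose values may change. We use the following facts freely.
\begin{itemize}
\item $|S_n|\ge e^{hn}$, by submultiplicativity.
\item A $\rho$-ball of radius $R$ contains at most $Ce^{CR}$ elements of $\Gamma$.
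\item $|g|\le C(1+\rho(1,g))$ for $g\in\Gamma$ \cite{LMR}.
\item A commuting family of semisimple matrices in $GL_m(\ZZ)$, $m\le3$, has at most $Cn^3$ members with spectral radius at most $e^n$. Indeed, the logarithms of the moduli of the eigenvalues define a homomorphism to $\RR^m$, and boundedly many elements are sent into the unit ball.
\end{itemize}

\subsection{A semigroup of aligned elements}

The first lemma is a version of the construction of Abels, Margulis and Soifer \cite{AMS}.

\begin{lem}\label{lem:cone}
There are a semigroup $\Sigma\subset\Gamma$, a finite set $F\subset\Gamma$ and frames $k_x$, $x\in\Sigma$, such that:
\begin{enumerate}
\item for each $g\in\Gamma$ there are $f_g,f'_g\in F$ with $\hat g:=f_ggf'_g\in\Sigma$;
\item if $x=pp'$ with $p,p'\in\Sigma\cup\{1\}$, then $\rho(p,k_xe^{\kappa(p)})\le C$ and $\kappa(x)=\kappa(p)+\kappa(p')+O(1)$.
\end{enumerate}
\end{lem}

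\begin{proof}
Fix $g_*\in\Gamma$ with distinct positive eigenvalues and work in an eigenbasis, ordered by decreasing eigenvalue. This changes $\kappa$ and $\rho$ by bounded amounts. On the big Bruhat cell write $g=u_gb_gv_g$, with factors lower unipotent, diagonal and upper unipotent. Define $\Sigma(\delta,M)$ by $\|u_g-1\|,\|v_g-1\|\le\delta$ and $\alpha(\log|b_g|),\beta(\log|b_g|)\ge M$. If $\delta$ is small and $g,g'\in\Sigma(2\delta,M)$, then $v_gu_{g'}=ubv$ with bounded factors, and
$$gg'=u_g(b_gub_g^{-1})\cdot b_gbb_{g'}\cdot(b_{g'}^{-1}vb_{g'})v_{g'}.$$
For large $M$, induction shows that all products of elements of $\Sigma(\delta,M)$ lie in $\Sigma(2\delta,M)$: split off the first factor to control the lower part, and the last to control the upper part. Let $\Sigma$ be generated by $\Gamma\cap\Sigma(\delta,M)$ and put $k_x=u_x$. Since $u_{gg'}^{-1}g=b_gu^{-1}v_g$, we get (2).

For (1), write $g=ke^{\kappa(g)}k'$ with $k,k'$ orthogonal. By Zariski density and compactness, there is $f$ in a fixed finite subset of $\Gamma$ such that $fk$ lies in a fixed compact subset of the big cell. Then $fg=ube^{\kappa(g)}y$ with $u,b,y$ bounded. Choose $f'$ for $yf'$ in the same way. Now $fgf'$ has bounded unipotent parts, and $g_*^Nfgf'g_*^N\in\Sigma(\delta,M)$ for a fixed large $N$.
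\end{proof}

The \emph{weight} of a finite set $\cX\subset\Sigma$ is $w(\cX)=\sum_{x\in\cX}e^{-h|x|}$.

\begin{lem}\label{lem:weight}
If, for every $m$, each element of $\Gamma$ is a product of $m$ elements of $\cX$ in at most $Q^m$ ways, then $w(\cX)\le Q$. Consequently $w(\cX)\le CN$ if $\kappa(\cX)$ is covered by $N$ unit cubes, and $|B_n|\le Cn^2e^{hn}$.
\end{lem}

\begin{proof}
We have $w(\cX)^m\le Q^m\sum_{|g|=O(m)}e^{-h|g|}=Q^me^{o(m)}$. By Lemma \ref{lem:cone}(2), the cubes containing $\kappa$ of the factors determine a factorization of a given element up to $C^m$ choices. For the last assertion take $\cX=\{\hat g:g\in B_n\}$.
\end{proof}

\subsection{A norm on positive functions}

For finitely supported $\phi\ge0$ on $\Gamma$, put $\|\phi\|_*=\sup_\pi\|(\pi\otimes\bar\pi)(\phi)\|$, the supremum being over weakly mixing $\pi$. Equivalently \cite{Pi},
$$\|\phi\|_*=\sup_{\pi,P,Q}\sum_g\phi(g)\operatorname{tr}\big(\pi(g)P\pi(g)^{-1}Q\big),$$
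where $P,Q$ are positive operators of Hilbert--Schmidt norm one. The traces are nonnegative. So $\|\cdot\|_*$ is monotone, translation invariant and submultiplicative, and $\max\phi\le\|\phi\|_*\le\sum\phi$. We call $\psi:\Gamma\to[0,1]$ a \emph{coefficient} if $\sum\phi\psi\le\|\phi\|_*$ for all such $\phi$.

\begin{lem}\label{lem:spec}
Let $\Gamma_x=\{g\in\Gamma:\|\kappa(g)-x\|\le3\}$, where $\alpha(x),\beta(x)\ge0$. There is $\theta>0$ such that $\|1_{\Gamma_x}\|_*\le Ce^{2\ell(x)-\theta\|x\|}$. Moreover $|\Gamma_x|\ge ce^{2\ell(x)}$ for large $\|x\|$.
\end{lem}

\begin{proof}
Let $\eta_r$ be the uniform probability measure on $\{g\in G:\|\kappa(g)-x\|\le r\}$, a bi-$SO(3)$-invariant set of volume comparable to $e^{2\ell(x)}$. In representations of $G$ without invariant vectors, the matrix coefficients of $SO(3)$-fixed unit vectors are at most $Ce^{-\theta\|\kappa(g)\|}$ \cite{Oh}. So $\eta_r$ has norm at most $Ce^{-\theta\|x\|}$ in all of them.

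Induce a representation $\Pi$ of $\Gamma$ to $G$, and compress $\eta_r$ to the sections that are constant on a small neighbourhood $O$ of the identity and vanish off $O\Gamma$. Up to a constant, the result is $\Pi(\phi_r)$, where $\phi_r(g)=\int_O\eta_r(ygO^{-1})\,dy$. We have $\phi_5\ge ce^{-2\ell(x)}1_{\Gamma_x}$ and $\phi_1\le Ce^{-2\ell(x)}1_{\Gamma_x}$. Taking $\Pi=\pi\otimes\bar\pi$ gives the first assertion. For trivial $\Pi$, the bound on $L^2_0(G/\Gamma)$ shows that $\sum\phi_1$ has a positive limit, which gives the second.
\end{proof}

\section{Random geodesics}\label{sec:proc}

Choose a set of geodesic words that is closed under subwords and contains one word for each element of $\Gamma$, such as the shortlex words. Let $\Omega\subset S^\ZZ$ be the associated subshift, with shift $T$. For $\omega=(s_i)$ define $g_t=g_t(\omega)$, $t\in\ZZ$, by $g_0=1$ and $g_t=g_{t-1}s_t$. The \emph{past} is $\cP=\sigma(s_i:i\le0)$, and the \emph{future} is $\sigma(s_i:i>0)$.

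A \emph{process} is an ergodic invariant probability measure $\PP$ of entropy $h$ on such a subshift. Let $P_n$ be the law of $g_n$. Then $H(g_n|\cP)=hn\le H(g_n)\le hn+O(\log n)$. The Shannon--McMillan--Breiman theorem and Borel--Cantelli show:
\begin{equation}\label{BC}
\text{if } |\mathcal B_n|\le e^{(h-c)n},\text{ then a.s. } g_n\notin\mathcal B_n\text{ for all large } n.
\end{equation}

There are two \emph{symmetries}: time reversal $g_t\mapsto g_{-t}$, and duality $g\mapsto{}^tg^{-1}$. They change the set of words or the generating set, which is harmless.

\subsection{Lyapunov exponents}

By Oseledets' theorem there are $\lambda=\lim\kappa(g_n)/n$ and measurable frames $k(\omega)$ such that a.s.
\begin{equation}\label{ose}
\rho\big(g_t,k(\omega)e^{t\lambda}\big)=o(|t|)\qquad(t\to\pm\infty),
\end{equation}
and $k(\omega)^{-1}g_tk(T^t\omega)$ commutes with $e^\lambda$. Since $h>0$, we have $\lambda\ne0$. Put $a=\alpha(\lambda)$ and $b=\beta(\lambda)$. The process is \emph{regular} if $a,b>0$.

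Let $E_i$ be the line spanned by column $i$ of $k(\omega)$, and $E_{ij}=E_i+E_j$. If $a>0$, then $E_1$ depends only on the future and $E_{23}$ only on the past, and $E_1$ is within $e^{-an+o(n)}$ of the top left singular line $\xi(g_n)$ of $g_n$. If $b>0$, then $E_{12}$ depends only on the future and $E_3$ only on the past. A random subspace $V$ is \emph{equivariant} if $V\circ T^t=g_t^{-1}V$. An equivariant line, even one defined on an extension of $\Omega$, lies in an Oseledets space, because its forward and backward exponents agree.

\subsection{Critical processes}

\begin{defn}
A process is \emph{critical} if $h<2\ell(\lambda)$ and, for every $n$, there is a coefficient $\psi_n$ with $\EE[-\log\psi_n(g_n)]\le H(g_n)-hn$.
\end{defn}

This property is preserved by the symmetries.

\begin{prop}\label{prop:crit}
If $\|1_{S_N}\|_*\ge e^{hN}$ for all $N$, then a critical process exists.
\end{prop}

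\begin{proof}
Following the entropy of convex corners \cite{CKLMS}, define
$$H_*(\mu)=\inf\Big\{-\int\log\phi\,d\mu:\ \|\phi\|_*\le1\Big\}$$
for a probability measure $\mu$ on $S_n$. This function is concave and upper semicontinuous, and $0\le H_*\le H$. Averaging two test functions shows that it is convex up to an error $\log2$. Convolving two shows that $H_*$ of the law of a product is at most the sum of $H_*$ of the laws of the factors.

Choose a coefficient $\psi$ with $\sum_{S_N}\psi\ge e^{hN}/2$, and let $\mu$ be proportional to $\psi1_{S_N}$. By Jensen's inequality $H_*(\mu)\ge hN-\log2$. Shift a $\mu$-random word to a uniformly random origin and take a limit as $N\to\infty$. Cut the word into pieces of length $n$ in all $n$ ways. Subadditivity, concavity and semicontinuity show that the limiting invariant measure satisfies $H_*(P_n)\ge hn$ for all $n$.

The functional $\lim H_*(P_n)/n=\inf H_*(P_n)/n$ is convex and at most $h$. So the invariant measures with this property form a nonempty compact face, and one of them is ergodic. It is a process.

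Let $\phi$ attain $H_*(P_n)$. The first order condition says that $\psi_n=P_n/\phi$, taken to be zero off the support of $P_n$, is a coefficient. It satisfies $\EE[-\log\psi_n(g_n)]=H(P_n)-H_*(P_n)$.

Finally let $X_n=\{g\in\Gamma:\|\kappa(g)-n\lambda\|\le\eps n\}$, so that $P_n(X_n)\to1$. Testing with $\frac12(1_{X_n}/\|1_{X_n}\|_*+\sigma_n)$ and using Lemma \ref{lem:spec} gives $h\le2\ell(\lambda)-\theta\|\lambda\|+C\eps$.
\end{proof}

\section{Degenerate processes}\label{sec:deg}

\begin{defn}
A process is \emph{degenerate} if, after applying symmetries, $a>0$ and the conditional law of $E_1$ given $\cP$ is a.s. carried by the lines in one plane.
\end{defn}

This section shows that degeneracy always has an arithmetic cause.

\begin{prop}\label{prop:deg}
After applying symmetries, a degenerate process has a primitive integer vector $v(\omega)$ with $v(T^t\omega)=\pm g_t^{-1}v(\omega)$. In particular $\lambda_2=0$, and the process is regular.
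\end{prop}

\begin{proof}
The last sentence follows from the first, since by recurrence $v$ has exponent zero. By duality it suffices to find an equivariant rational line or plane.

\emph{Step 1: an equivariant line with few possible values.} Let $V\ne\RR^3$ be the span of the support of the law of $E_1$ given $\cP$. Then $g_1(V\circ T)\subset V$, so $V$ has constant dimension and is equivariant. We claim that for all $K,\eps>0$ there are deterministic sets $\mathcal V_n$ of at most $e^{\eps n}$ subspaces such that a.s.
\begin{equation}\label{few}
V\text{ is within }e^{-Kn}\text{ of }\mathcal V_n\text{ for all large }n.
\end{equation}

Given the past, choose $\dim V$ separated balls of lines in $V$, each of positive conditional measure. By Birkhoff's theorem, $g_N$ has conditional probability $e^{-hN+o(N)}$. So for each ball there are $e^{hN-o(N)}$ elements $g\in S_N$ with $\xi(g)$ within $e^{-2aN/3}$ of it. Hence the lines $\xi(g)$ of $\dim V$ independent uniform elements of $S_N$ span a subspace within $e^{-aN/2}$ of $V$ with probability $e^{-o(N)}$. A $3e^{-aN/2}$-separated set of subspaces for which this probability exceeds $e^{-\eps'N}$ has at most $e^{\eps'N}$ elements. A maximal such set proves (\ref{few}), if $N$ is a large multiple of $n$ and $\eps'$ is small.

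Applying duality if necessary, we may assume that $V=\RR u$ with $\|u\|=1$.

\emph{Step 2: many matrices almost fix $V$.} Here and in Step 3, constants do not depend on $K$. Fix a set of positive measure on which (\ref{few}) holds uniformly. A.s., for all large $n$, there is a visit time $t\in[n/2,n]$ to this set.

To each pair $V',V''\in\mathcal V_n$ attach the class of those $g\in S_t$ for which $\|g\|\le e^{\lambda_1t+\eps n}$ and $gV''$ is within $e^{-(K-C)n}$ of $V'$. Then $g_t$ belongs to the class of a pair approximating $(V,V\circ T^t)$. By (\ref{BC}), for small $\eps$ and large $n$, that class has at least $e^{hn/4}$ elements $g$. After renaming $K$, all the matrices $z=gg_t^{-1}\in B_{2n}$ move $V$ by at most $e^{-Kn}$.

\emph{Step 3: integer covectors.} Let $N_n$ be the rational span of the integer covectors $\phi$ with $\|\phi\|\le e^{C_1n}$ and $|\phi u|\le e^{-Kn/10}$. Here $C_1$ is large and $K\gg C_1$. Then $N_n+N_{n+1}$ is a proper subspace, since any three of the spanning covectors have an integer determinant of modulus less than one.

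The vector $u$ is an approximate eigenvector of each $z$, with error $e^{-(K-C)n}$. Hence the rows of each $zz'-z'z$ lie in $N_n$. So do the rows of $q(z)$, for some irreducible rational factor $q$ of the characteristic polynomial of $z$. It follows that, if the matrices $z$ preserve $N_n^\perp$, their restrictions to it commute and are semisimple. There are then only $O(n^3)$ distinct restrictions.

In particular $N_n\ne0$. Apply this at a scale that is a small multiple of $n$, with a larger $K$. We obtain, for any $\delta,K>0$ and all large $n$, a primitive covector $\phi_n$ with $\|\phi_n\|\le e^{\delta n}$ and $|\phi_nu|\le e^{-Kn}$.

\emph{Step 4: $V$ has nonzero exponent.} The integer vector $\phi_n\times\phi_{n+1}$ has norm at most $e^{3\delta n}$ and is within $e^{-Kn/2}$ of the line $V$. For small $\delta$ and large $K$, its image under $g_n^{-1}$ or $g_{-n}^{-1}$ has norm less than one, so it vanishes. Thus $\pm\phi_n$ is eventually constant and $V$ lies in a rational plane. For the same reason $V$ is irrational. So this plane is unique, and therefore equivariant.

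\emph{Step 5: $V$ has exponent zero.} Now $V=E_2$ and $\lambda=(\lambda_1,0,-\lambda_1)$. If $\dim N_n=2$ for all large $n$, then $N_n$ is eventually constant and $V=N_n^\perp$ is rational. Suppose instead that $N_n=\QQ\phi$, with $\phi=\phi_n$, for arbitrarily large $n$. Since $\phi z\in N_n$, each $z$ preserves $\ker\phi$, and so $e^{hn/5}$ of them agree on it. For two of these,
$$g-g'=v\cdot\phi g_t\qquad\text{with }v\in\ZZ^3.$$
The covector $\phi$ has size at least $e^{-C\delta n}$ on $E_1$. Otherwise, as it almost vanishes on $E_2$, the nonzero integer covector $\phi g_r$ would have norm less than one for $r=\lceil2\delta n/\lambda_1\rceil$. Therefore $\|\phi g_t\|\ge e^{\lambda_1t-C\delta n}$ and $\|v\|\le e^{C(\delta+\eps)n}$. For small $\delta$ and $\eps$ there are fewer than $e^{hn/5}$ such vectors, a contradiction.
\end{proof}

\section{Parallel geodesics}\label{sec:par}

Let $\nu=(1,-2,1)/3$, so that $\alpha(\nu)=1$, $\beta(\nu)=-1$ and $\ell(\nu)=0$. Fix an integer $K$ and $\eps>0$. For an integer $d\ge1$, two paths $(p_t)$, $(p'_t)$ in $\Gamma$ are \emph{$d$-parallel} if there is a frame $k$ with
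$$\rho(p_t,ke^{t\lambda})\le\eps d,\qquad\rho(p'_t,ke^{t\lambda+d\nu})\le\eps d\qquad(0\le t\le Kd).$$

\begin{defn}
A regular process is \emph{isolated} if there are $K,\eps$ and measurable sets $\Omega_d\subset\Omega$ with the following properties. Almost every $\omega$ lies in $\Omega_d$ for all large $d$. If $\omega,\omega'\in\Omega_d$, then no left $\Gamma$-translates of $(g_t(\omega))$ and $(g_t(\omega'))$ are $d$-parallel.
\end{defn}

The goal of this section is the following rigidity statement.

\begin{thm}\label{thm:iso}
A regular process that is degenerate or satisfies $h<2\ell(\lambda)$ becomes isolated after applying symmetries.
\end{thm}

For an equivariant subspace $V$, put $h(V)=H(s_1|\cP,V)$. By the chain rule and Birkhoff's theorem, $H(g_n|\cP,V)=nh(V)$, and a.s. the conditional probability of $g_n$ given $(\cP,V)$ is $e^{-nh(V)+o(n)}$. The theorem rests on two propositions.

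\begin{prop}\label{prop:ineq}
If a regular process is not degenerate and $h<2\ell(\lambda)$, then $h(E_{12})+h(E_{13})<h$ after applying symmetries.
\end{prop}

\begin{prop}\label{prop:leap}
A regular process with $h(E_{12})+h(E_{13})<h$ is isolated.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Only the degenerate case remains. Take $v$ from Proposition \ref{prop:deg}, and define $\Omega_d$ by $\|g_t^{-1}v\|\le e^{\eps d}$ for $0\le t\le Kd$. Suppose two such paths are $d$-parallel, and let $v'$ be the translated vector of the second. Then $\|e^{-t\lambda-d\nu}k^{-1}v'\|\le e^{C\eps d}$ for $0\le t\le Kd$.

At $N=\lfloor Kd/2\rfloor$, the middle coordinate of $e^{-N\lambda}k^{-1}v'$ is therefore at most $e^{-2d/3+C\eps d}$. The other two are at most $e^{-d}$ if $K$ is large, by the bounds at $t=0$ and $t=Kd$. For small $\eps$, the nonzero integer vector $p_N^{-1}v'$ has norm less than one, which is absurd.
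\end{proof}

\subsection{An entropy inequality}

Write $\dim$ for Hausdorff dimension, and let $0<s\le1$ and $0<t\le2$. Suppose a planar set $Z$ meets each line of a family of dimension at least $t$ in a set of dimension at least $s$. We use two published bounds.
\begin{enumerate}
\item[(F1)] $\dim Z\ge s+\min(s,t)$ \cite{LS,HSY}.
\item[(F2)] If $s<1$ and $s<t$, then $\dim Z\ge2s+\eps(s,t)$ with $\eps(s,t)>0$ \cite{OS}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:ineq}]
Suppose that $h(E_{12})+h(E_{13})\ge h$ for the process and all its images under the symmetries. Regard $E_1$ as a point and $E_{12}$ as a line of the projective plane. Put $\gamma=h(E_{12})/a$, and let $D$ be the infimum of the dimensions of the Borel sets that contain $E_1$ with positive probability. Let $\gamma^*,D^*$ be the same quantities for the dual process, in which $E_1$ and $E_{12}$ exchange roles.

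\emph{Step 1: $\gamma>0$.} Otherwise $h(E_{13})=h$, so the future is independent of $E_{13}$ given the past. Since $E_{13}$ is a function of $\omega$, it is then $\cP$-measurable, and the process is degenerate. The same applies to all the images.

\emph{Step 2: the law of $E_1$ given $(\cP,E_{12})$ vanishes on sets of dimension less than $\gamma$.} Restrict to a set on which $k(\omega)$ is bounded, and on which (\ref{ose}) and the asymptotics of the conditional probabilities are uniform. Countably many such sets exhaust $\Omega$.

Suppose two points of this set have the same $E_{12}$, and their $E_1$ are within $e^{-an}$. Then $j=k(\omega)^{-1}k(\omega')$ has $j_{31}=j_{32}=0$ and $j_{21}=O(e^{-an})$. So $j^{n\lambda}$ is bounded and $\rho(g_n(\omega),g_n(\omega'))=o(n)$. A ball of radius $e^{-an}$ thus accounts for $e^{o(n)}$ values of $g_n$, and has restricted conditional measure at most $e^{-\gamma an+o(n)}$. The mass distribution principle gives the claim. In particular $\gamma\le1$ and $D\ge\gamma$.

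\emph{Step 3: $D\le2\gamma$.} Let $[\cdot]$ denote the cell in a partition into cells of size $e^{-an}$. Since $g_n$ determines $E_1$ up to $e^{-an+o(n)}$ and $\cP$ determines $E_3$,
$$H([E_{13}]\,|\,\cP)\le I(g_n;E_{13}|\cP)+o(n)=n(h-h(E_{13}))+o(n)\le\gamma an+o(n).$$
Steps 1 and 2 for the reversed process show that $E_3$ has a nonatomic law given the future and $E_{23}$. Hence $E_{13}$ has a nonatomic law given the future.

Take two copies $\omega,\omega'$ of the process, conditionally independent given $g_n$. By martingale convergence, the law of $(E_{13},E'_{13})$ converges to a law giving no mass to the diagonal. So the angle between these lines is bounded below in probability, while both pass within $e^{-an+o(n)}$ of $E_1$. Consequently
$$H([E_1]\,|\,\cP,\cP')\le2\gamma an+o(n).$$
On the other hand, conditional independence gives
$$I([E_1];\cP,\cP')\le I(g_n;\cP,\cP')+o(n)\le2I(g_n;\cP)+o(n)=o(n).$$
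So the law of $E_1$ has entropy dimension at most $2\gamma$, which bounds $D$.

\emph{Step 4: full dimension.} By Step 2, a Borel set that contains $E_1$ with positive probability satisfies the hypothesis of (F1) and (F2) with $(s,t)=(\gamma,D^*)$. The dual statement also holds. We may assume $\gamma\le\gamma^*$. Then (F1) gives $D^*\ge\gamma^*+\min(\gamma^*,D)>\gamma$. By (F2) and Step 3 we must have $\gamma=1$. Hence $\gamma^*=1$, and $D=2$ by (F1).

By the dual of Step 2 and Marstrand's slicing inequality, a Borel set of flags that contains $(E_1,E_{12})$ with positive probability has dimension at least $D+\gamma^*=3$. Consider again a set on which $k(\omega)$ is bounded and (\ref{ose}) is uniform. By (\ref{entries}), its flags with a given $g_n$ lie in a box with sides $e^{-an}$, $e^{-bn}$ and $e^{-(a+b)n}$, up to factors $e^{o(n)}$. So all its flags are covered by $e^{(h+a+b)n+o(n)}$ balls of radius $e^{-(a+b)n}$. Therefore $h+a+b\ge3(a+b)$, contrary to $h<2\ell(\lambda)$.
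\end{proof}

\subsection{Encoding two geodesics alternately}

\begin{proof}[Proof of Proposition \ref{prop:leap}]
Put $3\chi=h-h(E_{12})-h(E_{13})>0$. For $V=E_{12}$ and $V=E_{13}$, martingale convergence and Lusin's theorem provide an integer $r$ and a strictly positive probability kernel $q_V(s_1|s_{1-r},\dots,s_0,V)$, continuous in the plane $V$, with $\EE[-\log q_V]\le h(V)+\chi/2$.

Choose $K$ large and then $\eps$ small. Let $\Omega'_d$ be the set where, for $0\le t\le Kd$, the distance in (\ref{ose}) is at most $\eps d$ and the $t$-th Birkhoff sums of both functions $\log q_V$ are within $\eps d$ of their means. Almost every $\omega$ lies in $\Omega'_d$ for all large $d$.

We count the paths $p_t=g_t(\omega)$, $0\le t\le Kd$, with $\omega\in\Omega'_d$, that are $d$-parallel to a translate $(p'_t)$ of the path of some $\omega'\in\Omega'_d$. Let $k$ be the common frame, $N=\lfloor Kd/2\rfloor$ and $n=\lfloor d/a\rfloor$.

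Say that a frame $\tilde k$ \emph{fits} $p_t$ or $p'_t$ if it satisfies the corresponding inequality in the definition of $d$-parallel. Then $j=k^{-1}\tilde k$ has $\|(j^{\pm1})^x\|\le e^{C\eps d}$ at the position $x$ of that point. Suppose $\tilde k$ fits two points of one path that are at least $N$ steps apart. Halfway between them, (\ref{entries}) makes all off-diagonal entries smaller than $e^{-d}$. So the diagonal entries of $j^{\pm1}$ have modulus at least $e^{-C\eps d}$.

Write $k_{12},k_{13}$ for the planes spanned by the indicated columns of $k$. They are the kernels of rows 3 and 2 of $k^{-1}$. Let $p$ be a point of either path, at position $y$. Applying (\ref{entries}) to these rows of $j^{-1}$ gives, for a suitable $C'$:
\begin{enumerate}
\item[(i)] $p^{-1}\tilde k_{12}$ is within $e^{-\eps d}$ of $p^{-1}k_{12}$ if $\tilde k$ fits a point at position $x$ with $\beta(x-y),\ell(x-y)\ge C'\eps d$;
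\item[(ii)] $p^{-1}\tilde k_{13}$ is within $e^{-\eps d}$ of $p^{-1}k_{13}$ if $\tilde k$ fits points at positions $x,x'$ with $\alpha(x-y),\beta(y-x')\ge C'\eps d$.
\end{enumerate}
The Oseledets frame of each path, suitably translated, fits both of its endpoints. So for $|t-N|\le n$, the planes $p_t^{-1}k_{1i}$ are within $e^{-\eps d}$ of $E_{1i}(T^t\omega)$, and likewise for $p'_t$ and $\omega'$.

Now record the following data in order.
\begin{enumerate}
\item The path $p_0,\dots,p_N$. There are $|S_N|$ choices. From these data alone, choose $\tilde k$ fitting $p_0$ and $p_N$.
\item The point $p'_{N-n}$ and the $r$ letters before it. Its position $y$ satisfies $\alpha(y)=aN+O(1)$ and $0\le\beta(y)\le bN$. By (\ref{entries}) it is within $C\eps d$ of $\tilde ke^y$, so there are $e^{C\eps d}$ choices.
\item The next $n$ letters of $(p'_t)$. Assign to each possible continuation the product of the kernels $q_{E_{12}}$, evaluated at the planes $(p'_t)^{-1}\tilde k_{12}$. These products sum to one. By (i) with $x=N\lambda$, the planes are nearly correct along the true continuation at all but $C\eps d$ times. So there are at most $\exp(n(h(E_{12})+\chi/2)+C\eps d)$ choices.
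\item The next $n$ letters of $(p_t)$. We now know $p'_N$, and choose a new $\tilde k$ fitting $p_0,p_N,p'_N$. Apply (ii) with $x=N\lambda+d\nu$ and $x'=0$. As before, there are at most $\exp(n(h(E_{13})+\chi/2)+C\eps d)$ choices.
\item The remaining letters of $(p_t)$. There are $|S_{Kd-N-n}|$ choices.
\end{enumerate}
The total is at most $\exp(hKd-2\chi n+C\eps d)\le\exp(hKd-\chi n)$ for small $\eps$ and large $d$. Remove from $\Omega'_d$ the points whose $g_{Kd}$ has been counted. By (\ref{BC}), the remaining sets $\Omega_d$ have the required properties.
\end{proof}

\section{Inserting a random element}\label{sec:ins}

In this section the process is of one of two kinds:
\begin{enumerate}
\item[(I)] it is regular and isolated;
\item[(II)] $a=0$ and $\EE\,\alpha(\kappa(g_n))=O(\log n)$.
\end{enumerate}
An asymptotic statement holds \emph{typically} if it holds in probability as $n\to\infty$ along a set of density one. We will prove:

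\begin{lem}\label{lem:aep}
Along a set of $n$ of density one, $\EE|\log P_n(g_n)+hn|=o(\log n)$.
\end{lem}

\begin{thm}\label{thm:ins}
In case (II), assume in addition that typically $\alpha(\kappa(g_n))=o(\log n)$. Then in either case there are no coefficients $\psi_n$ such that typically $\psi_n(g_n)\ge n^{-o(1)}$. In particular the process is not critical.
\end{thm}

The last assertion follows from the preceding one and Lemma \ref{lem:aep}.

\subsection{Paths along a flat}

Let $L\to\infty$, and let $R\to\infty$ with $R=o(\log L)$. By (\ref{ose}) there is $\eps_L\to0$ such that, with probability tending to one,
$$\rho(g_u,k(\omega)e^{u\lambda})\le R+\eps_L|u|\quad\text{for all }u\in\ZZ$$
and, in case (I), $\omega\in\Omega_d$ for all $d\ge R$. A time $t$ is \emph{good} if $T^t\omega$ has these properties.

A \emph{block} is an element $A=g_{t_1}^{-1}g_{t_2}$ with $t_1,t_2$ good and $t_2-t_1\ge L$. In a product $x=p\hat Ap'$ with $p,p'\in\Sigma\cup\{1\}$, it traces the path $p_t=pf_Ag_{t_1}^{-1}g_t$, $t_1\le t\le t_2$. Let $y(t)$ be the position of the point of $k_xe^\fa$ nearest to $p_t$. It is a Lipschitz function of $t$.

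\begin{lem}\label{lem:flat}
In case (I), for good $t$ and $t,t+u\in[t_1,t_2]$,
\begin{equation}\label{track}
\rho(p_{t+u},k_xe^{y(t)+u\lambda})\le CR+C\eps_L|u|.
\end{equation}
Moreover there is $\delta>0$ with the following property. Suppose two blocks, in two factorizations of $x$, have good points whose levels differ by $O(R)$, and both continue for $U$ more steps. If these points are within $\delta U$ of each other, then they are within $CR$.
\end{lem}

\begin{proof}
The frames $p_tk(T^t\omega)$ all lie on one flat $k'e^\fa$, at positions $y'(t)$. Normalize $k'$ so that $y'(t_1)=y(t_1)$. For good times $t,t'$,
\begin{equation}\label{order}
y'(t')-y'(t)=(t'-t)\lambda+O(R+\eps_L|t'-t|).
\end{equation}
Thus $y'(t_2)-y'(t_1)$ has decreasing coordinates, so it equals $\kappa(A)+O(R)$. By Lemma \ref{lem:cone}, $j=k_x^{-1}k'$ satisfies $\|j^y\|\le e^{CR}$ at $y=y'(t_1)$ and $y=y'(t_2)$. By (\ref{entries}), the same holds on the parallelogram where $\alpha$ and $\beta$ lie between their values at these points. By (\ref{order}), $y'(t)+u\lambda$ is within $CR+C\eps_L|u|$ of that parallelogram. This proves (\ref{track}).

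In the second assertion, the two positions differ by $\pm d\nu+O(R)$ for an integer $d\ge0$. If $d\ge CR$ and $\delta$ is small, then $Kd\le U$, and (\ref{track}) makes the continuations $d$-parallel in one order or the other. This contradicts goodness.
\end{proof}

Define $\cX_L\subset\Sigma\cap B_{5L}$ as follows. In case (I) it consists of the elements $\hat Ap'$ with $A$ a block and $p'\in\Sigma\cup\{1\}$. In case (II) it consists of the elements with $\alpha(\kappa(x))\le\log^2L$.

\begin{lem}\label{lem:XL}
$w(\cX_L)\le L^{1+o(1)}$.
\end{lem}

\begin{proof}
In case (II), $\kappa(\cX_L)$ is covered by $O(L\log^2L)$ unit cubes, and Lemma \ref{lem:weight} applies.

In case (I), consider a factorization of a given element into $m$ members of $\cX_L$. For each partial product $p$, record the integer parts of $\ell(\kappa(p))$ and $10\alpha(\kappa(p))/(\delta L)$. There are at most $(CL)^m$ records. If two factorizations have the same record, Lemma \ref{lem:flat} with $U=L$ shows that corresponding partial products are within $CR$. They also lie within a bounded distance of the flat. So each record allows at most $(CR^2)^m$ factorizations, and Lemma \ref{lem:weight} applies again.
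\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:aep}]
For $L\le n<2L$, the sets $\{g\in S_n:\hat g\in\cX_L\}$ have $P_n$-measure tending to one. By Lemma \ref{lem:XL}, all but $o(L)$ of them have at most $e^{hn}L^{o(1)}$ elements. Put $Y_n=-(\log P_n(g_n)+hn)/\log n$. Then typically $Y_n^+\to0$. The growth bound gives $\PP(Y_n>y)\le Cn^{2-y}$, so this convergence holds in $L^1$. Since $\EE Y_n\ge0$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ins}}

Suppose the coefficients $\psi_n$ exist. Below, ``with high probability'' refers to $L\to\infty$.

\emph{Step 1: the random product.} In case (II), the matrix $k(\omega)^{-1}g_tk(T^t\omega)$ lies in $GL_2\times GL_1$. By hypothesis we can choose $R=o(\log L)$ so that, for $t$ uniform in $[0,3L]$, with high probability $g_t$ is within $R$ of the line $k(\omega)e^{\RR\lambda}$. In this case we add that requirement to the definition of a good time.

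Choose integers $t_1\in[0,L]$ and $n\in[L,1.1L]$ uniformly, independently of each other and of $\omega$. Put $A_t=g_{t_1}^{-1}g_{t_1+t}$ and $A=A_n$. The expected proportion of times in $[0,3L]$ that are not good is $o(1)$. So is the expected proportion of $t\le2L$ at which
\begin{equation}\label{large}
\psi_t(A_t)\ge L^{-o(1)}
\end{equation}
fails. By the Hardy--Littlewood maximal inequality, with high probability $A$ is a block, and in \emph{every} initial or final interval of it, all but a proportion $o(1)$ of the times are good. For final intervals the same holds for (\ref{large}). Let $B$ be an independent copy of $A$.

Fix a small $\eta>0$ and apply Lemma \ref{lem:spec} at the vector $(\eta\log L)\lambda$. Let $s=\hat g$, where $g$ is uniform in the corresponding subset of $\Gamma$ and independent of everything else. Then
\begin{equation}\label{conn}
|s|\le C\eta\log L,\qquad\kappa(s)=(\eta\log L)\lambda+O(1),\qquad\|\operatorname{law}(s)\|_*\le L^{-c\eta}.
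\end{equation}
Put $x=\hat As\hat B$. With high probability $x\in\cX_L$.

\emph{Step 2: a second factorization.} By Lemma \ref{lem:XL}, with high probability the conditional probability of $x$ given $s$ is at least $L^{-1-o(1)}e^{-h|x|}$. By Lemma \ref{lem:aep}, with high probability the pair $(A,B)$ has probability at most $L^{-2+o(1)}e^{-h(|A|+|B|)}$. So, with high probability, its conditional probability given $(x,s)$ is at most
\begin{equation}\label{post}
L^{-1+o(1)}e^{h(|x|-|A|-|B|)}\le L^{-0.9},
\end{equation}
if $\eta$ is small.

Given $(x,s)$, Lemma \ref{lem:cone} allows only $O(1)$ pairs with $\kappa(\hat A)$ in a given unit cube, and so $O(L^2)$ pairs in all. The conditional probability is therefore at least $L^{-3}$ with high probability. By (\ref{post}),
\begin{equation}\label{short}
|x|\ge|A|+|B|-C\log L.
\end{equation}

Take a second copy of the whole construction, conditionally independent of the first given $(x,s)$, so that $x=\hat A's\hat B'$. It has the same law as the first, so all the statements above apply to it. Put
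$$M=\|\kappa(\hat A')-\kappa(\hat A)\|/\|\lambda\|.$$
By (\ref{post}) and the count of pairs, $M\ge L^{1/3}$ with high probability. By (\ref{ose}), $\kappa(\hat A')-\kappa(\hat A)=(|A'|-|A|)\lambda+o(L)$, so $M\le0.1L+o(L)$.

\emph{Step 3: the block $A'$ runs along $B$.} We match times by level. Suppose an interval of levels, of length comparable to $M$, is crossed by two blocks, each within $O(M)$ steps of one of its ends. For each integer in the interval, choose a time in each block whose level is within $O(1)$ of it. Each time is chosen $O(1)$ times. By Step 1, all but $o(M)$ of the pairs consist of good times.

In case (I), first match $B$ and $B'$ on the levels just beyond both of their starting points. Matched points are $o(L)$ apart and both blocks continue for $L/2$ steps. By Lemma \ref{lem:flat}, good matched points are within $CR$. With (\ref{track}) this yields
\begin{equation}\label{long}
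\kappa(\hat A')-\kappa(\hat A)=\pm M\lambda+o(M).
\end{equation}
By symmetry the sign is $+$ with probability $\frac12-o(1)$, and we restrict to that event. The levels of the first $M/2$ steps of $B$ are then crossed by $A'$ during its last $M+o(M)$ steps. Matched points are $o(M)$ apart and both blocks continue for $M/3$ steps. So good matched points are again within $CR$.

In case (II), the good points of a block lie within $R$ of its own line. Their positions along that line satisfy (\ref{order}), as one reads from the multiplicative $GL_1$ entry. By (\ref{conn}) and Lemma \ref{lem:cone}, the endpoints of all four blocks lie within $CR$ of the line $k_xe^{\RR\lambda}$. By convexity of the distance, so do all their good points. Hence (\ref{long}) holds, and good matched points are within $CR$, in this case too.

In both cases, with probability $\frac12-o(1)$, there are at least $cM$ times $u\in[1,M]$ for which
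\begin{equation}\label{match}
A'_t=f^{-1}\hat Asf_BB_uz\qquad\text{and}\qquad\psi_t(A'_t)\ge L^{-o(1)}
\end{equation}
for some $t$, some $f\in F$ and some $z\in\Gamma$ with $\rho(1,z)\le CR$. Since $t=|A'_t|$, the triangle inequality and (\ref{short}) give $\big|t-|A|-u\big|\le C\log L$.

\emph{Step 4: averaging over $s$.} Consider
$$\Psi=\sum_{u=1}^{L}\frac1u\sum_{t,f,z}\psi_t\big(f^{-1}\hat Asf_BB_uz\big),$$
where $t,f,z$ run over the ranges just described. The inner sum has $L^{o(1)}$ terms. By (\ref{match}), $\EE\Psi\ge L^{-o(1)}$. But $s$ is independent of $A$ and $B$, and each $\psi_t$ is a coefficient. So (\ref{conn}) gives $\EE\Psi\le L^{-c\eta+o(1)}$, a contradiction. \qed

\begin{cor}\label{cor:nondeg}
No process is degenerate.
\end{cor}

\begin{proof}
After symmetries, a degenerate process has an equivariant integer vector $v$ and is isolated, by the proof of Theorem \ref{thm:iso}. The representation $\pi$ on $\ell^2(\ZZ^3\setminus0)$ is weakly mixing, because all orbits are infinite. Let $\zeta$ be a strictly positive even unit vector in it. The coefficient $\psi(g)=\langle\pi(g)\zeta,\zeta\rangle^2$ satisfies $\psi(g_n)\ge\zeta(v)^2\zeta(v\circ T^n)^2$, which is bounded below in probability. This contradicts Theorem \ref{thm:ins}.
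\end{proof}

\section{Singular directions}\label{sec:sing}

It remains to verify the hypotheses of Theorem \ref{thm:ins} for processes that are not regular.

\begin{prop}\label{prop:sing}
If $a=0$, then $\EE\,\alpha(\kappa(g_n))=O(\log n)$, and typically $\alpha(\kappa(g_n))=o(\log n)$.
\end{prop}

\subsection{Escape from hyperplanes}

For random walks, much more general estimates of the following kind are proved in \cite{BB}.

\begin{lem}\label{lem:escape}
There are $c,C,K>0$ such that, for every unit vector $v$ and unit covector $\phi$,
$$\#\{g\in S_n:|\phi gv|\le e^{-Kn}\}\le Ce^{(h-c)n}.$$
\end{lem}

\begin{proof}
We first prove the same bound for the sets $\{g\in S_n:gV'=V\}$, uniformly over lines $V,V'$. By duality it then holds for planes as well.

Suppose such sets have $e^{hN-o(N)}$ elements for a sequence of radii $N$. Choose a uniform word in the set and mark time $t$ by the line $g_t^{-1}V$. The mark is determined by the letters up to $t$, and also by the letters after $t$. Shift to a uniformly random origin and pass to a limit. We obtain an invariant measure on an extension of $\Omega$, with an equivariant line $V$. The chain rule, together with concavity and upper semicontinuity of conditional entropy, gives $H(s_1|\cP,V)\ge h$, and the same in reversed time. Since $h$ is the largest possible entropy, both quantities equal $h$ in almost every ergodic component.

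In such a component we have a process for which $V$ is independent of the future given the past, and of the past given the future. Reversing time if necessary, assume $b>0$. If $V\subset E_{12}$, then given the past, $E_{12}$ contains a fixed line. If $V=E_3$, then $E_3$ is determined by the future. Either way the process is degenerate, contrary to Corollary \ref{cor:nondeg}.

A subgroup of $\Gamma$ that does not span $M_3(\QQ)$ preserves a rational line or plane, or lies in a cubic field. Hence its cosets have $\sigma_n$-measure at most $Ce^{-cn}$.

Take $r$ independent uniform elements of spheres of radius at least $n$. Let $q_r(d)$ be the supremum of the probability that a rational space $W$ of linear forms on $M_3$, with $\dim W\ge d\ge1$, vanishes at their product. If $W$ has a zero in $\Gamma$, its stabilizer under left translation does not span $M_3(\QQ)$. Duplicate the first factor by Cauchy--Schwarz. The two resulting translates of $W$ either coincide or span a larger space, so
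$$q_r(d)^2\le Ce^{-cn}+q_{r-1}(d+1),\qquad q_r(9)=0.$$
Thus $q_9(1)$ is exponentially small. Now $1_{S_N}\le1_{S_{n_1}}*\dots*1_{S_{n_9}}$ whenever $\sum n_i=N$. Taking the $n_i$ nearly equal, we find that a proper rational subspace of $M_3$ contains at most $Ce^{(h-c)N}$ elements of $S_N$.

Finally, by Cramer's rule, the set in the lemma spans a proper subspace when $K$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sing}}

Write $\alpha(g)=\alpha(\kappa(g))=2\log\|g\|-\log\|g^{-1}\|$, and let $\Delta(A,B)=\log(\|A\|\|B\|/\|AB\|)$. Then
\begin{equation}\label{super}
\alpha(AB)\ge\alpha(A)+\alpha(B)-2\Delta(A,B).
\end{equation}
Suppose $B=gB'$ with $|g|=m$. Let $\phi$ be a top right singular covector of $A$, and $v$ a top left singular vector of $B'$. Then $\|AB\|\ge\|A\|\|B'\||\phi gv|$. By Lemma \ref{lem:escape}, for a large constant $K'$:
\begin{equation}\label{cancel}
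\text{given $A,B',m$, at most $Ce^{(h-c)m}$ elements $g$ have $\Delta(A,gB')\ge K'm$.}
\end{equation}

Apply this to $A=g_n$, $B=g_n^{-1}g_{2n}$ and $m=\lfloor\Delta(A,B)/K'\rfloor$, which is at most $n$ if $K'$ is large. Encoding $g_{2n}$ by $m,A,B',g$ and using the growth bound, we get
$$2hn\le H(g_{2n})\le2hn+C\log n-c\,\EE m.$$
So $\EE\Delta\le C\log n$, and $\EE\alpha(g_{2n})\ge2\EE\alpha(g_n)-C\log n$. Since $\EE\alpha(g_n)=o(n)$, iteration gives $\EE\alpha(g_n)\le C_0\log n$. This is the first assertion.

The process is now of kind (II), so Lemma \ref{lem:aep} applies. Fix an integer $i\ge1$ and $\eps>0$. Put $m=\lfloor\eps\log n\rfloor$, $A=g_{in}$ and $B=g_{in}^{-1}g_{(i+1)n}=gB'$. For a set of $n$ of density one, the lemma applies to the three lengths $in$, $n-m$ and $(i+1)n$. With high probability $(A,B')$ then lies in a set of $e^{h((i+1)n-m)}n^{o(1)}$ pairs. By (\ref{cancel}), these pairs account for at most $e^{h(i+1)n}n^{-c\eps+o(1)}$ words with $\Delta\ge K'm$. By the lemma again, such a set has probability tending to zero. Thus typically $\Delta(A,B)=o(\log n)$.

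For fixed $r$, apply (\ref{super}) successively to $r$ consecutive pieces of length $n$. Along a set of density one,
$$r\,\EE\min(\alpha(g_n),\log n)\le\EE\alpha(g_{rn})+o(\log n)\le(C_0+o(1))\log n.$$
As $r$ is arbitrary, the second assertion follows. \qed

\section{Proofs of the main theorems}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A regular process is not critical, by Theorems \ref{thm:iso} and \ref{thm:ins}. Any other process has $a=0$ after a symmetry, and is not critical by Proposition \ref{prop:sing} and Theorem \ref{thm:ins}. So Proposition \ref{prop:crit} gives an $N$ with $\|1_{S_N}\|_*<e^{hN}$.

Since $1_{S_{n+m}}\le1_{S_n}*1_{S_m}$, the sequence $\|1_{S_n}\|_*$ is submultiplicative. Hence $\|\sigma_n\|_*$ and $\|\bar\sigma_n\|_*$ are at most $Ce^{-cn}$. For any probability measure $\mu$ and unit vectors $v,v'$,
$$|\langle\pi(\mu)v,v'\rangle|^2\le\sum_g\mu(g)|\langle\pi(g)v,v'\rangle|^2\le\|\mu\|_*.$$
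This proves the theorem. By monotonicity, it also gives exponential decay of $\|\pi(\mu_n)\|$ whenever $\mu_n\le e^{o(n)}\bar\sigma_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
The representation $\pi$ on $\ell^2(\Gamma/\Lambda)$ is weakly mixing, and $\bar\sigma_n(g\Lambda)=\langle\pi(\bar\sigma_n)\delta_\Lambda,\delta_{g\Lambda}\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg} and Remark \ref{rem}]
Finite-dimensional unitary representations of $SL_3(\ZZ)$ have finite image, by superrigidity \cite{Ma}. So the orthogonal complement of $L^2(\mathcal F)$ in $L^2(X)$ is weakly mixing. For a totally ergodic action $\mathcal F$ is trivial.

The operators $Q_nf=\mu_n(f-\EE[f|\mathcal F])$ have norm at most $Ce^{-cn}$ on $L^2$, and at most $2$ on $L^1$ and $L^\infty$. By interpolation their norms decay exponentially on $L^p$ for $1<p<\infty$. Summing over $n$ gives the maximal inequality.

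For $f\in L\log L$, cut $f$ at height $e^{cn/2}$ to obtain
$$\sum_n\|Q_nf\|_1\le\sum_n\Big(Ce^{-cn/2}+2\int_{|f|>e^{cn/2}}|f|\,dm\Big)<\infty.$$
Hence $Q_nf\to0$ almost everywhere.
\end{proof}

\begin{thebibliography}{CKLMS}
\bibitem[AMS]{AMS} H. Abels, G. Margulis and G. Soifer, Semigroups containing proximal linear maps, Israel J. Math. 91 (1995).
\bibitem[AL]{AL} G. Arzhantseva and I. Lysenok, Growth tightness for word hyperbolic groups, Math. Z. 241 (2002).
\bibitem[BB]{BB} O. Becker and E. Breuillard, Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks, arXiv:2512.15364.
\bibitem[BN1]{BN1} L. Bowen and A. Nevo, Geometric covering arguments and ergodic theorems for free groups, arXiv:0912.4953.
\bibitem[BN2]{BN2} L. Bowen and A. Nevo, Von Neumann and Birkhoff ergodic theorems for negatively curved groups, arXiv:1303.4109.
\bibitem[Bu]{Bu} A. Bufetov, Convergence of spherical averages for actions of free groups, Ann. of Math. 155 (2002).
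\bibitem[BKK]{BKK} A. Bufetov, M. Khristoforov and A. Klimenko, Ces\`aro convergence of spherical averages for measure-preserving actions of Markov semigroups and groups, arXiv:1101.5459.
\bibitem[CDS]{CDS} R. Coulon, F. Dal'Bo and A. Sambusetti, Growth gap in hyperbolic groups and amenability, Geom. Funct. Anal. 28 (2018).
\bibitem[CKLMS]{CKLMS} I. Csisz\'ar, J. K\"orner, L. Lov\'asz, K. Marton and G. Simonyi, Entropy splitting for antiblocking corners and perfect graphs, Combinatorica 10 (1990).
\bibitem[DY]{DY} L. Ding and W. Yang, Growth gaps and exponential genericity in acylindrically hyperbolic groups, arXiv:2607.25578.
\bibitem[EK]{EK} M. Einsiedler and A. Katok, Invariant measures on $G/\Gamma$ for split simple Lie groups, Comm. Pure Appl. Math. 56 (2003).
\bibitem[EKL]{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, Invariant measures and the set of exceptions to Littlewood's conjecture, Ann. of Math. 164 (2006).
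\bibitem[FN]{FN} K. Fujiwara and A. Nevo, Maximal and pointwise ergodic theorems for word-hyperbolic groups, Ergodic Theory Dynam. Systems 18 (1998).
\bibitem[GN]{GN} A. Gorodnik and A. Nevo, The Ergodic Theory of Lattice Subgroups, Princeton University Press, 2010.
\bibitem[HSY]{HSY} K. H\'era, P. Shmerkin and A. Yavicoli, An improved bound for the dimension of $(\alpha,2\alpha)$-Furstenberg sets, Rev. Mat. Iberoam. 38 (2022).
\bibitem[LL]{LL} F. Ledrappier and P. Lessa, Exact dimension of Furstenberg measures, Geom. Funct. Anal. 33 (2023).
\bibitem[Le]{Le} E. Leuzinger, Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces, Comment. Math. Helv. 78 (2003).
\bibitem[LMR]{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, Publ. Math. IH\'ES 91 (2000).
\bibitem[LS]{LS} N. Lutz and D. Stull, Bounding the dimension of points on a line, Inform. and Comput. 275 (2020).
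\bibitem[Ma]{Ma} G. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.
\bibitem[N1]{N1} A. Nevo, Harmonic analysis and pointwise ergodic theorems for noncommuting transformations, J. Amer. Math. Soc. 7 (1994).
\bibitem[N2]{N2} A. Nevo, Pointwise ergodic theorems for actions of groups, Handbook of Dynamical Systems, vol. 1B, Elsevier, 2006.
\bibitem[NS]{NS} A. Nevo and E. Stein, A generalization of Birkhoff's pointwise ergodic theorem, Acta Math. 173 (1994).
\bibitem[Oh]{Oh} H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, Duke Math. J. 113 (2002).
\bibitem[OS]{OS} T. Orponen and P. Shmerkin, On the Hausdorff dimension of Furstenberg sets and orthogonal projections in the plane, Duke Math. J. 172 (2023).
\bibitem[Pi]{Pi} G. Pisier, Quadratic forms in unitary operators, Linear Algebra Appl. 267 (1997).
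\bibitem[SY]{SY} A. Skenderi and G. Yehuda, Growth gaps and generating sets, arXiv:2608.19101.
\end{thebibliography}

\end{document}
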